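\documentclass{amsart}
\usepackage{amssymb,stmaryrd}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}\newcommand{\bT}{\mathbf T}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}\newcommand{\cG}{\mathcal G}\newcommand{\cN}{\mathcal N}
\newcommand{\fX}{\mathfrak X}\newcommand{\fN}{\mathfrak N}\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}\newcommand{\be}{\mathbf e}
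\newcommand{\rH}{\mathrm H}\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Char}{Char}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ver}{Ver}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Col}{Col}\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\tor}{tor}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title[The anticyclotomic Main Conjecture at Eisenstein primes]
{The anticyclotomic Main Conjecture for newforms\\ at arbitrary split Eisenstein primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform and $K$ an imaginary quadratic field in which $p$ and the primes dividing the level split. We prove the Iwasawa Main Conjecture for the Bertolini--Darmon--Prasanna $p$-adic $L$-function of $f/K$ whenever the residual representation of $f$ is reducible. There is no condition on the weight, the nebentypus, the slope, the power of $p$ in the level or the discriminant of $K$, and $p=2$ is allowed. This extends a theorem of Keller--Yin for ordinary forms. For an arbitrary residual representation, we show that the Main Conjecture is invariant under congruences.
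\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Statement of the main results}
Let $p$ be a prime and $K$ an imaginary quadratic field in which $p=v\bar v$ splits, where $v$ is induced by a fixed embedding $\overline\Q\hookrightarrow\overline\Q_p$. Let $F/\Q_p$ be a sufficiently large finite extension, with integers $\cO$ and uniformizer $\varpi$. Let $\Gamma$ be the Galois group of the anticyclotomic $\Z_p$-extension of $K$ and $\Lambda=\cO\llbracket\Gamma\rrbracket=\cO\llbracket T\rrbracket$. Write $\Psi\colon G_K\to\Lambda^\times$ for the tautological character, and put $W=W(\overline\F_p)$ and $\Lambda^\nr=\Lambda\hat\otimes_{\Z_p}W$. For each split prime $\ell\ne p$ choose a prime $\fl\mid\ell$ of $K$.

A \emph{pair} $(f,\xi)$ consists of
\begin{itemize}
\item a cuspidal newform $f$ of weight $k\ge1$ and nebentypus $\epsilon_f$, such that every prime dividing its level splits in $K$ (any power of $p$ may divide the level);
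\item a continuous character $\xi\colon G_K\to\cO^\times$, unramified outside $p$ and the primes $\bar\fl$, with $\xi\circ\Ver=\epsilon_f\chi^k$.
\end{itemize}
Here $\chi$ is the cyclotomic character and $\Ver$ is the transfer. Allowing $\xi$ to ramify at the primes $\fl$ would give nothing new, since $f$ and $\xi$ can be twisted by the same Dirichlet character.

Let $V_f$ be the $p$-adic representation on which geometric Frobenius at a good prime $\ell$ has trace $a_\ell(f)$. Then $V=V_f\otimes\xi$ is conjugate self-dual. Choose a stable lattice $\cT\subset V$ and put
\[
\bT=\cT\otimes_\cO\Lambda(\Psi),\qquad M=\bT\otimes_\Lambda\Lambda^\vee .
\]
Let $\fX(f,\xi)$ be the Pontryagin dual of the group of classes in $\rH^1(K,M)$ that are unramified outside $\bar v$. Let $\cL(f,\xi)\in\Lambda^\nr$ be the Bertolini--Darmon--Prasanna $p$-adic $L$-function (see \S\ref{ss:L}). The Main Conjecture is the assertion
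\begin{equation}\tag{IMC}
\fX(f,\xi)\text{ is $\Lambda$-torsion and }\Char(\fX(f,\xi))\Lambda^\nr=(\cL(f,\xi)).
\end{equation}

If $f$ has weight $2r$ and trivial nebentypus and $\xi=\chi^r$, this is the conjecture studied by Keller--Yin \cite{KY}. (Complex conjugation exchanges our $(\bar v,\Psi)$ with their $(v,\Psi^{-1})$.) They prove it at Eisenstein primes, for $p>2$ and $D_K\neq-3$ odd, in two cases: when $r$ is odd and $f$ is ordinary of level prime to $p$, and when $f$ has weight $2$ and multiplicative reduction \cite[Theorems 1 and 4]{KY}. We remove all of these conditions.

\begin{maintheorem}\label{A}
Let $(f,\xi)$ be a pair such that the residual representation of $f$ is reducible over $\overline\F_p$. Then \textup{(IMC)} holds, and both sides have $\mu$-invariant $0$.
\end{maintheorem}

Call two pairs $(f,\xi)$ and $(f',\xi')$ \emph{congruent} if $\xi\equiv\xi'$ and $a_\ell(f)\equiv a_\ell(f')$ modulo $\varpi$ for almost all $\ell$. The second theorem has no hypothesis on the residual representation.

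\begin{maintheorem}\label{B}
Let $(f,\xi)$ and $(f',\xi')$ be congruent pairs.
\begin{enumerate}
\item If $\fX(f,\xi)$ is finitely generated over $\cO$, then so is $\fX(f',\xi')$, and $\cL(f',\xi')\in\Char(\fX(f',\xi'))\Lambda^\nr$.
\item If \textup{(IMC)} holds for $(f,\xi)$, then it holds for $(f',\xi')$.
\end{enumerate}
\end{maintheorem}

\begin{maincorollary}\label{C}
Let $p>3$ and let $D_K\ne-3$ be odd. Let $E/\Q$ be an elliptic curve with good ordinary reduction at $p$ and surjective mod $p$ representation, all of whose bad primes split in $K$. Then \textup{(IMC)} holds for every pair $(f,\chi^r)$ such that $V_f(r)$ has residual representation $E[p]$.
\end{maincorollary}

\subsection{Method of proof and outline of the paper}
As in \cite{CGLS,KY}, we combine one divisibility with an equality of Iwasawa invariants. The difference is that we use no Euler system for $f$ itself. After Euler factors are removed, both sides of (IMC) are power series over the big Hecke algebra. It is therefore enough to prove the divisibility for a Zariski dense set of forms. We use forms of weight $2$ and slope less than $1$ whose nebentypus is primitive at $p$. Heegner points suffice for these.

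In Section~\ref{s:alg} we present all the Selmer groups by a single square matrix. Its determinant commutes with reduction modulo $\varpi$, so no case distinction on the residual characters arises. In Section~\ref{s:an} we show that the analytic $\mu$-invariant vanishes, and we compare the two sides modulo $\varpi$ in the Eisenstein case. Section~\ref{s:koly} proves the divisibility in weight $2$. There Kolyvagin's argument is run over $F\llbracket T\rrbracket$. The residue field has characteristic $0$, so neither residual reducibility nor $p=2$ produces error terms. Section~\ref{s:imc} contains the density statement and the proofs of the main results.

\subsection{Examples}
Ramanujan's $\Delta$ is residually reducible at $2,3,5,7$ and $691$. It is non-ordinary at the first four primes, and $r=6$ is even. Theorem~\ref{A} applies at all five primes, for every $K$ in which the prime splits. It also applies to every elliptic curve over $\Q$ with a rational $p$-isogeny, whatever the reduction type, over every Heegner field in which $p$ splits. This includes $p=2$ for curves with a rational point of order $2$. An example of weight $1$ is $\eta(z)\eta(23z)$ at $p=3$.

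\subsection{Relation to previous works}
The comparison with Katz's $p$-adic $L$-function is due to Kriz \cite{Kri} and Castella--Grossi--Lee--Skinner \cite{CGLS}. It was developed further in \cite{CGS,KY}, and in \cite{KY2} for elliptic curves of potentially good ordinary reduction. For non-ordinary forms of level prime to $p$, Kobayashi--Ota \cite{KO} proved one divisibility after inverting $p$, and Lei--Zhao \cite{LeZ} made it integral under further hypotheses.

Propagation along congruences goes back to \cite{EPW}. It was carried out over deformation spaces for Kato's conjecture in \cite{Nak,FW}, and cases of it for (IMC) are in \cite{Ngu}.

Several of our tools are adapted from other work. The matrix of Section~\ref{s:alg} is in the spirit of Fukaya--Kato \cite{FK}. The reduction of $\mu=0$ to a linear independence statement follows Sinnott \cite{Sin} and Hida \cite{Hid}; see \cite{Hsi} for residually irreducible cusp forms. The local theory in \S\ref{ss:local} is a version of Perrin-Riou's \cite{PR}, and the twisting in \S\ref{ss:twist} is that of \cite{KO}. The induction in \S\ref{ss:bound} is modelled on Howard's \cite{How}. Ultraprimes are due to Sweeting \cite{Swe}. They were applied at non-ordinary primes by Loeffler--Zerbes \cite{LZ}, and by Marannino--Zerman \cite{MZ} to Heegner points for residually irreducible forms of level prime to $p$. The congruences between types in \S\ref{ss:dense} follow Scholze \cite{Sch} and Emerton--Pa\v sk\=unas \cite{EP}.

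\subsection{Future work}
We do not prove (IMC) for all irreducible residual representations. Theorem~\ref{B} reduces that problem to one pair in each congruence class. Levels divisible by non-split primes are not treated either, because the local terms at such primes need not have $\mu$-invariant $0$.

\subsection{Notation}
We write $\doteq$ for equality up to a unit, $c$ for complex conjugation, $\Frob$ for arithmetic Frobenius and $K[n]$ for ring class fields. We fix $N\ge5$, prime to $p$ and divisible only by split primes, which is a multiple of the tame levels of the forms considered. Put $\fN=\prod\fl^{\ord_\ell N}$, and let $S$ be the set of primes of $K$ dividing $Np$. For $g=\sum a_nq^n$ put $g^\flat=\sum_{(n,Np)=1}a_nq^n$.

In $\Gal(\Q_p^{\rm ab}/\Q_p)$, let $\tau_a$ be the inertia element with $\chi(\tau_a)=a$, and let $\Fr$ be the Frobenius lift with $\chi(\Fr)=1$.

The field $K$ ramifies at a prime not dividing $Np$. Hence $G_K$ and $G_\Q$ have the same image in $\mathrm{GL}(V_f)$, and $V$ is absolutely irreducible by \cite{Rib}.

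\section{Algebraic side}\label{s:alg}

\subsection{A square presentation}
Let $\Sigma\subset S$ contain $v$ but not $\bar v$. For a discrete $p$-primary $G_{K,S}$-module $M$, let $\tilde\rH^i_\Sigma(M)$ be the cohomology of
\[
\mathrm{Cone}\Big(C^\bullet(G_{K,S},M)\to\bigoplus_{w\in\Sigma}C^\bullet(K_w,M)\Big)[-1].
\]

\begin{proposition}\label{matrix}
Let $\mathfrak G$ be a quotient of $G_{K,S}$ with an open pro-$p$ subgroup. There is a square matrix $\mathcal A$ over $\Z_p\llbracket\mathfrak G\rrbracket$ such that, functorially in the discrete $p$-primary $\mathfrak G$-module $M$, the groups $\tilde\rH^1_\Sigma(M)$ and $\tilde\rH^2_\Sigma(M)$ are the kernel and cokernel of $\mathcal A\colon M^n\to M^n$.
\end{proposition}
\begin{proof}
The cone has the form $\Hom(P_\bullet,M)$, where $P_\bullet$ is a complex of projective profinite $\Z_p\llbracket\mathfrak G\rrbracket$-modules in degrees $\ge0$. Projective covers exist, so we may take $P_\bullet$ minimal. Then $\Hom(P_i,M)=\tilde\rH^i_\Sigma(M)$ for each of the finitely many simple modules $M$.

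These groups are finite. They vanish for $i=0$ because $\Sigma\ne\emptyset$. They vanish for $i\ge3$ by Poitou--Tate duality, because $K$ is totally imaginary and $\Sigma\ne S$. The Euler characteristics of $M$ over $G_{K,S}$ and over $K_v$ are both $(\#M)^{-1}$, and those at $w\nmid p$ are $1$. So the groups for $i=1$ and $i=2$ have the same order.

Hence $P_1\cong P_2$ is finitely generated, and the other $P_i$ vanish. Adding a contractible complex makes $P_1$ and $P_2$ free.
\end{proof}

Unless stated otherwise, $\Sigma$ is the set of primes dividing $\fN v$. For a continuous representation $\rho$ of $\mathfrak G$ on a finite free module over a complete local ring, put
\[
\cF(\rho)=\det\rho(\mathcal A).
\]
This commutes with base change and is multiplicative in exact sequences. Given a pair, we take for $\mathfrak G$ the Galois group over $K$ of the maximal pro-$p$ extension, unramified outside $S$, of the field cut out by $\overline V_f^{\rm ss}$ and $\bar\xi$. The same $\mathfrak G$ and $\mathcal A$ then serve all congruent pairs of tame level dividing $N$.

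\subsection{Selmer groups}
In this subsection $\cT$ is any $\cO$-lattice with an action of $\mathfrak G$. We also allow $\Gamma$ to be replaced by the Galois group $\Gamma_K$ of the $\Z_p^2$-extension, with tautological character $\Psi_K$. Define $\bT$, $M$ and $\fX$ as in the introduction. For $w\nmid p$ put $P_w(\bT)=\det(1-\Frob_w^{-1}\mid\bT^{I_w})$. If $w$ is split then $\Psi(\Frob_w)\ne1$, so $P_w(\bT)$ is not divisible by $\varpi$.

\begin{proposition}\label{euler}
The module $\fX$ is torsion if and only if $\cF(\bT)\ne0$. In that case
\[
\cF(\bT)\cdot\Char(\rH^0(K,M)^\vee)=\Char(\fX)\prod_{\ell\mid N}P_\fl(\bT)\,P_{\bar\fl}(\bT^*(1)).
\]
\end{proposition}
\begin{proof}
Let $w\mid N$. Since $w$ does not split completely in the tower, the unramified classes in $\rH^1(K_w,M)$ vanish. Thus $\rH^1(K_w,M)$ is the module of Frobenius invariants of $M_{I_w}(-1)$. The duals of $\rH^0(K_w,M)$ and $\rH^1(K_w,M)$ are therefore torsion, with characteristic ideals generated by $P_w(\bT)$ and $P_w(\bT^*(1))$.

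The module $M^{I_v}$ is cotorsion. The kernel and cokernel of $\Frob_v-1$ on it are $\rH^0(K_v,M)$ and $\rH^1_{\rm ur}(K_v,M)$, so their duals have the same characteristic ideal.

Put $\Sigma'=S\setminus\{\bar v\}$. By the above, $\fX^\vee$, $\tilde\rH^1_\Sigma(M)$ and $\tilde\rH^1_{\Sigma'}(M)$ have the same corank. The dual of $\tilde\rH^1_\Sigma(M)$ is the cokernel of a square matrix with determinant $\cF(\bT)$. This gives the first claim.

If the corank is $0$, then Proposition~\ref{matrix} for $\Sigma'$ gives $\tilde\rH^2_{\Sigma'}(M)=0$. So $\rH^1(G_{K,S},M)\to\bigoplus_{w\in\Sigma'}\rH^1(K_w,M)$ is onto. Now take characteristic ideals in
\[
0\to\rH^0(K,M)\to\bigoplus_{w\in\Sigma}\rH^0(K_w,M)\to\tilde\rH^1_\Sigma(M)\to\rH^1(G_{K,S},M)\to\bigoplus_{w\in\Sigma}\rH^1(K_w,M).\qedhere
\]
\end{proof}

\subsection{Comparison I: Algebraic Iwasawa invariants}
For a pair put $\mathcal E(f,\xi)=\prod_{\ell\mid N}P_\fl(\bT)$.

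\begin{corollary}\label{algcomp}
The module $\fX(f,\xi)$ is torsion if and only if $\cF(\bT)\neq0$, and then $(\cF(\bT))=\mathcal E(f,\xi)^2\Char(\fX(f,\xi))$. The reduction of $\cF(\bT)$ modulo $\varpi$ is the product of the $\cF(\bar\psi\otimes\Psi)$, where $\bar\psi$ runs over the Jordan--H\"older factors of $\cT/\varpi$.
\end{corollary}
\begin{proof}
The group $\rH^0(K,M)$ is finite because $V$ is absolutely irreducible. Conjugate self-duality gives $P_{\bar\fl}(\bT^*(1))=P_\fl(\bT)$. The last claim follows from the definition of $\cF$.
\end{proof}

\section{Analytic side}\label{s:an}

\subsection{$p$-adic $L$-functions}\label{ss:L}

\subsubsection{The Bertolini--Darmon--Prasanna $p$-adic $L$-function}
The Igusa tower classifies elliptic curves $E$ over $p$-adically complete rings together with an embedding $\iota\colon\mu_{(Np)^\infty}\hookrightarrow E$. Let $\mathbb V$ be Katz's ring of functions on it of finite tame level. We use the following facts \cite{Kat76,Kat81}.
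\begin{enumerate}
\item[(K1)] The Igusa curves are geometrically irreducible, and $q$-expansion is injective on $\mathbb V/p$. A classical form $g$ of weight $k$, character $\epsilon$ and level dividing a power of $Np$ lies in $\mathbb V\otimes F$. It has \emph{weight character} $w_g=\epsilon\chi^k$, meaning that $g(E,a\iota)=w_g(a)g(E,\iota)$.
\item[(K2)] A canonical lift $x$ over $W$ has a universal deformation $x(t)$ over $W\llbracket t-1\rrbracket$, where $t$ is the Serre--Tate coordinate. The operator $q\,d/dq$ becomes $t\,d/dt$, and in weight $2$ the differential $g\,dq/q$ becomes $g(x(t))\,dt/t$.
\item[(K3)] An isogeny $x\to x'$ of degree $n$ prime to $p$ that respects $\iota$ lifts to $x(t^n)\to x'(t)$. The quotient of $x(t)$ by $\mu_p$ is $(\Fr x)(t^p)$.
\end{enumerate}
Let $\mu_{g,x}$ be the measure on $\Z_p$ with $\int t^a\,d\mu_{g,x}(a)=g(x(t))$. For a continuous function $\theta$ on $\Z_p$, (K2) gives
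\[
\int\theta(a)t^a\,d\mu_{g,x}(a)=(g\otimes\theta)(x(t)),\qquad g\otimes\theta=\sum\theta(n)a_nq^n.
\]

Fix $x=(E,\iota)$, where $E$ has CM by $\cO_K$ and $\iota$ has image $E[(\fN v)^\infty]$. Write $\fa*x$ for its quotient by $E[\fa]$. The main theorem of complex multiplication and (K3) give
\begin{equation}\label{CM}
\Frob_\fa x=\bar\fa^{-1}*x,\qquad \sigma(x(\zeta))=(\sigma x)(\sigma\zeta)
\end{equation}
for $\fa$ prime to $\bar\fN\bar v$, $\sigma\in G_K$ and $\zeta\in\mu_{p^\infty}$.

Let $g\in\mathbb V\otimes\cO$ have a weight character, and let $\xi$ be unramified outside $\bar\fN p$ with $\xi\circ\Ver=w_g$. Define
\begin{equation}\label{theta}
\Theta(g,\xi)=\sum_\sigma\int_{\Z_p^\times}\xi\Psi(\sigma\tau_a^{-1})\,d\mu_{g,\sigma x}(a)\in\Lambda^\nr,\qquad\cL(f,\xi)=\Theta(f,\xi)^2.
\end{equation}
Here $\sigma$ runs over representatives of $\Gal(K[1]/K)$ with $\chi(\sigma)=1$.

For a character $\nu$ of $\Gamma$, put $\theta(a)=\xi\nu(\tau_a)^{-1}$, extended by zero to $\Z_p$, and $\eta=\xi\nu\cdot(\theta\circ\chi)$. Then
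\begin{equation}\label{period}
\Theta(g,\xi)(\nu)=\sum_\sigma\eta(\sigma)\,(g\otimes\theta)(\sigma x).
\end{equation}
By \eqref{CM} this does not depend on the representatives. For $\theta(a)=a^j$ it is the CM period whose square is the $p$-adic $L$-function of \cite[Theorem 5.9]{BDP} and \cite[\S3]{CH}. So $\cL(f,\chi^r)$ is, up to a unit, the function used in \cite{CGLS,KY,BCS}. The relation to central values in greater generality is in \cite{Hsi,LZZ}; we do not need it.

Three formal properties will be used. First, Frobenius on $W$ multiplies $\Theta$ by the unit $\xi\Psi(\Fr)^{-1}$. So statements about the ideal $(\Theta)$ can be checked on one factor of $\Lambda^\nr$. Second, $\Theta$ is unchanged when $g$ and $\xi$ are twisted by the same character of $\Z_p^\times$. Third, the operator $g(q)\mapsto g(q^\ell)$, for $\ell\mid N$, moves $x$ to $\bar\fl^{-1}*x=\Frob_\fl x$. It therefore multiplies $\Theta$ by $\xi\Psi(\Frob_\fl)^{-1}$. With local--global compatibility for $V_f$, this gives
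\begin{equation}\label{deplete}
\Theta(f^\flat,\xi)=\mathcal E(f,\xi)\,\Theta(f,\xi).
\end{equation}

\subsubsection{The Katz $p$-adic $L$-function}
For $\mathfrak f$ prime to $p$ there is an integral measure $\mu_{\mathfrak f}$ on $\Gal(K(\mathfrak fp^\infty)/K)$ with the following property \cite[II.4.14]{dS}. Let $k\ge1$ and $j\ge0$. Let $\lambda$ be a Hecke character of conductor $\mathfrak f$ with $\lambda((a))=a^{k+j}\bar a^{-j}$ for $a\equiv1\bmod\mathfrak f$. Then
\begin{equation}\label{katz}
\int\lambda\,d\mu_{\mathfrak f}=\Big(\frac{\Omega_p}{\Omega_\infty}\Big)^{k+2j}\frac{(2\pi)^j(k+j-1)!}{|D_K|^{j/2}}\Big(1-\frac{\lambda(v)}p\Big)\big(1-\lambda(\bar v)^{-1}\big)L(\lambda^{-1},0).
\end{equation}
For $\psi\colon\mathfrak G\to\cO^\times$ put $\cL_{\rm Katz}(\psi)=\int(\psi\Psi_K)^c\,d\mu_{\mathfrak f}$, where $\mathfrak f$ is the prime-to-$p$ conductor of $\psi^c$. Let $\fX_K(\psi)$ be the module $\fX$ attached to $\psi$ over $\Gamma_K$.

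\begin{theorem}\label{rubin}
The module $\fX_K(\psi)$ is torsion. Its characteristic ideal is prime to $\varpi$, and after inverting $p$ it is generated by $\cL_{\rm Katz}(\psi)$.
\end{theorem}
\begin{proof}
The first and last assertions are the two-variable Main Conjecture. It was proved by Rubin \cite{Rub}, and for all $p$ and all characters by Johnson-Leung--Kings \cite{JLK}. The passage from elliptic units to $\mu_{\mathfrak f}$ is by the Coleman map \cite[I.3, II.4, III.1]{dS}.

Consider the $\Z_p$-extension of $K$ unramified outside $\bar v$, composed with a finite abelian extension of $K$. Its $\bar v$-ramified Iwasawa module is finitely generated over $\Z_p$, by \cite{Gil} for $p\ge5$ and \cite{OV} for $p=2,3$. The primes of $\Sigma$ are finitely decomposed in this tower. So $\tilde\rH^1_\Sigma$ of $\bar\psi$ over this $\Z_p$-extension is finite. Hence $\cF(\psi\Psi_K)$ has a specialization that is nonzero modulo $\varpi$. Now use Proposition~\ref{euler}.
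\end{proof}

\subsection{The analytic $\mu$-invariant}

\begin{theorem}\label{mu}
If $a_1(g)=1$, then $\Theta(g,\xi)\not\equiv0\pmod\varpi$.
\end{theorem}
\begin{proof}
Suppose that $\Theta$ vanishes under some map $W\otimes\cO\to\overline\F_p$. For $b\in\Z_p^\times$ put $g_b=\sum_{n\equiv b\,(p^2)}a_nq^n$. For $s\in G_K$ put
\[
x_s=(sx)(t^{\chi(s)}),\qquad h_s=\xi(s)\,g_{1/\chi(s)}(x_s)\in\overline\F_p\llbracket t-1\rrbracket .
\]
By (K3), \eqref{CM} and $\xi\circ\Ver=w_g$, the series $h_s$ is unchanged when $s$ is multiplied by a transfer. So it depends only on the image of $s$ in $\Gal(K[p^\infty]/K)$. Let $\Delta$ be the torsion subgroup of that group.

Restrict the measure $\Theta$ to the image of $1+p^2\Z_p$ under $a\mapsto\Psi(\tau_a)^{-1}$. By \eqref{theta}, its Amice transform is $\frac12\#\cO_K^\times\cdot\sum_{s\in\Delta}h_s$. The integer $\frac12\#\cO_K^\times$ is prime to $p$, because $p$ splits. Hence
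\begin{equation}\label{relation}
\sum_{s\in\Delta}h_s=0.
\end{equation}

\emph{Step 1: isogenous terms.} Let $E_s$ be the elliptic curve over $\overline\F_p((t-1))$ underlying $x_s$. It is not isotrivial. Suppose $E_s$ is geometrically isogenous to $E_1$. All prime-to-$p$ torsion is rational, so a generator of $\Hom(E_1,E_s)\cong\Z$ is defined over $\overline\F_p\llbracket t-1\rrbracket$.

By Serre--Tate theory its reduction acts on the multiplicative and \'etale parts by scalars of equal valuation. Since it is a generator, its degree is prime to $p$. It also lifts to $W\llbracket t-1\rrbracket$. Its kernel is cyclic, and is of the form $E[\fa]$ on the special fibre.

Specializing at all $t=\zeta$ and using \eqref{CM}, we find $s=\Frob_\fa$ on $K[p^\infty]$. As $s$ has finite order, a power of $\fa$ is generated by a rational integer. So $\fa$ is a product of distinct ramified primes.

For such $s$, with $n=\mathrm N\fa$, the series $h_s$ is the expansion of $\xi(s)g_{1/n}(q^n)$ at $x(t)$. Here $x(t)$ is given the $\Gamma_0$-structure defined by the ramified primes. So the terms of \eqref{relation} with $E_s$ isogenous to $E_1$ add up to $\Phi(x(t))$, where $\Phi$ is a function on an irreducible Igusa curve of finite level. The $q$-expansion of $\Phi$ is $q+\cdots$, so $\Phi$ is not constant.

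\emph{Step 2: monodromy.} Choose a split prime $\ell\nmid NpD_K$. Choose a generator $\lambda$ of a power of $\fl$ that is congruent to $1$ modulo all the finite levels involved. By (K3), the substitution $t\mapsto t^{(\lambda/\bar\lambda)^j}$ replaces each $x_s$ by its quotient by a cyclic group $C_{s,j}$ of order $\mathrm N\lambda^j$.

Let $k_0\subset\overline\F_p((t-1))$ be a finitely generated extension of $\overline\F_p$ over which the $x_s$ are defined at these levels. Let $k_1$ be obtained from $k_0$ by adjoining $E_s[\ell^\infty]$ for all $E_s$ not isogenous to $E_1$. Substituting in \eqref{relation} gives $\Phi(x(t)/C_{1,j})\in k_1$. So the $j$-invariant of $E_1/C_{1,j}$ has degree at most $\deg\Phi$ over $k_1$.

By Igusa's theorem, each $E_s/k_0$ has $\ell$-adic monodromy algebra $\mathfrak{sl}_2$. Suppose the image of $G_{k_1}$ in $\mathrm{SL}(T_\ell E_1)$ were not open. Goursat's lemma would then identify $V_\ell E_1$ with one of the adjoined $V_\ell E_s$ on an open subgroup of $G_{k_0}$. Comparing determinants, the identification descends to a field finitely generated over $\F_p$. This contradicts the isogeny theorem of Zarhin and Mori \cite[Ch.~XII]{MB}.

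So the $G_{k_1}$-orbits of the $C_{1,j}$ have unbounded size. Since $\mathrm{End}(E_1)=\Z$, distinct cyclic subgroups give distinct $j$-invariants. This contradicts the degree bound.
\end{proof}

\subsection{Comparison II: Analytic Iwasawa invariants}

\begin{theorem}\label{eis}
If $f$ is residually reducible, then $\cF(\bT)\doteq\Theta(f^\flat,\xi)^2\ne0$ in $\overline\F_p\llbracket T\rrbracket$.
\end{theorem}
\begin{proof}
Write the constituents of the dual of $\overline V_f$, in either order, as $\bar\epsilon_1\bar\chi^{k-1+i}$ and $\bar\epsilon_2\bar\chi^i$. Here $\epsilon_1,\epsilon_2$ are Dirichlet characters whose orders and conductors $N_1,N_2$ are prime to $p$. In this proof $k\ge3$ is an auxiliary integer with $\epsilon_1\epsilon_2(-1)=(-1)^k$. This parity condition is automatic for odd $p$, and for $p=2$ we take $k$ even. Let
\[
G(z)=\frac{N_1^k(k-1)!}{2(-2\pi\sqrt{-1})^k\,\mathfrak g(\epsilon_1^{-1})}\sum_{(a,b)\ne(0,0)}\frac{\epsilon_2(a)\epsilon_1^{-1}(b)}{(aN_1z+b)^k},
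\]
where $\mathfrak g$ is a Gauss sum. Then $a_n(G)=\sum_{d\mid n}\epsilon_1(d)\epsilon_2(n/d)d^{k-1}$.

Choose $\xi_G\equiv\xi\chi^{-i}$, unramified outside $\bar\fN p$, with $\xi_G\circ\Ver=w_G$ and $\xi_G(\tau_a)=a^{-j_0}$ for some $j_0\ge0$. The two conditions are compatible on $\cO_K^\times$, since $\cO_K^\times/\{\pm1\}$ has order prime to $p$. By (K1),
\begin{equation}\label{cong}
\Theta(f^\flat,\xi)\equiv\Theta(G^\flat,\xi_G)\pmod\varpi .
\end{equation}
The character $\psi=\epsilon_2^{-1}\xi_G$ lifts a constituent of $\cT/\varpi$.

We claim that $\Theta(G,\xi_G)\doteq\cL_{\rm Katz}(\psi)|_\Gamma$. This is the computation underlying Katz's construction (compare \cite{Kri}); we check that it needs no hypothesis on $p$ or $D_K$.

Take a character $\nu$ of $\Gamma$ with $\nu(\tau_a)=a^{-h}$ for some $h>0$. Evaluate at $\nu^n$ for $n\ge0$. Put $j=j_0+nh$ and $\lambda=(\psi\nu^n)^c$. Then $\lambda$ is as in \eqref{katz}, with conductor $\fN_1\bar\fN_2$, where $\fN_i=\prod\fl^{\ord_\ell N_i}$. In \eqref{period}, the $p$-depletion contributes $(1-\lambda(v)/p)(1-\lambda(\bar v)^{-1})$, by the argument for \eqref{deplete}.

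At CM points, $q\,d/dq$ agrees with the Maass--Shimura operator up to the periods \cite{Kat76}. The $j$-th iterate of that operator sends
\[
(az+b)^{-k}\longmapsto\frac{(k+j-1)!}{(k-1)!}\,(-4\pi\,\mathrm{Im}\,z)^{-j}\,\frac{(a\bar z+b)^j}{(az+b)^{k+j}} .
\]
At the point with lattice $\fa$, the series $G$ is a sum over $\mathfrak b=\bar\fN_1\fa$. The residues $a\bmod N_2$ and $b\bmod N_1$ are coordinates on $\mathfrak b/\bar\fN_2\mathfrak b$ and $\mathfrak b/\fN_1\mathfrak b$. So each term of \eqref{period} is a multiple of a partial $L$-series of $\lambda^{-1}$.

Summing over ideal classes gives \eqref{katz} times $c_0c_1^n$. The constants $c_0,c_1$ are built from $\frac12\#\cO_K^\times$, roots of unity, $N_1$, the Gauss sum, and values of $p$-adic characters at primes dividing $N$. They are $p$-adic units.

Hence the ratio of the two power series is multiplied by $c_1$ under twisting by $\nu$. Its divisor is finite and invariant under this twist, so it is empty. The ratio is thus a constant times a unit, and its values show that the constant is a unit. This proves the claim.

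Depleting $G$ at $\ell\mid N$ multiplies $\Theta$ by $P_\fl(\psi\Psi)P_{\bar\fl}((\psi\Psi)^{-1}\chi)$. Apply Theorem~\ref{rubin} and Proposition~\ref{euler} over $\Gamma_K$, where the $\rH^0$ term is pseudo-null. Specializing to $\Gamma$, we get $\Theta(G^\flat,\xi_G)\doteq c_2\,\cF(\psi\Psi)$ for an integral constant $c_2$. By Theorem~\ref{mu}, $c_2$ is a unit.

So \eqref{cong} gives $\Theta(f^\flat,\xi)\doteq\cF(\bar\psi\Psi)\neq0$ modulo $\varpi$. The order of the two constituents was arbitrary, so this holds for both. Now apply Corollary~\ref{algcomp}.
\end{proof}

\section{A Kolyvagin system argument in weight $2$}\label{s:koly}

Call a newform $g$ of weight $2$ \emph{good} if
\begin{itemize}
\item its level is $N_gp^{r_0}$ with $N_g\mid N$ and $r_0\ge1$,
\item the $p$-part of its nebentypus has conductor $p^{r_0}$, and
\item $\alpha=a_p(g)$ satisfies $\ord_p\alpha<1$.
\end{itemize}
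Put $\beta=p/\alpha$, so $\ord_p\beta>0$. Both $\alpha$ and $\beta$ have complex absolute value $\sqrt p$.

\begin{theorem}\label{wt2}
Let $(g,\xi)$ be a pair with $g$ good. Then $\fX(g,\xi)$ is torsion, and its characteristic ideal divides $\cL(g,\xi)$ in $\Lambda^\nr[1/p]$.
\end{theorem}

We may enlarge $F$ and twist $\xi$ by any character of $\Gamma$. So it suffices to prove
\begin{equation}\label{goal}
\len\fX(g,\xi)_{(T)}\le2\ord_T\Theta(g,\xi).
\end{equation}
Put $R=F\llbracket T\rrbracket$, $V=V_g\otimes\xi$ and $V_j=V\otimes(R/T^j)(\Psi)$.

\subsection{Heegner points}
Fix $r\ge\max(r_0,2)$. Let $X/\Q$ be the compactified modular curve classifying embeddings $\mu_{Np^r}\hookrightarrow E$. Let $\Pi\colon X\to A$ be a parametrization of the abelian variety attached to $g$, chosen so that the maximal order $\cO_g$ of the Hecke field acts on $A$. After multiplying $\Pi$ by an integer, it kills the cusps.

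A subscript $\cO$ denotes $p$-adic completion followed by extension of scalars from $\cO_g\otimes\Z_p$ to $\cO$. Then $\cT_A=(T_pA)_\cO$ is a lattice in $V_g(1)$. So $V=V_g(1)\otimes\xi_0$ with $\xi_0=\xi\chi^{-1}$.

Let $m$ be a squarefree product of inert primes and $n\ge r$. Let $K_{m,n}$ be the class field of
\[
\{u\in(\hat\Z+mp^n\hat\cO_K)^\times: u\equiv1\bmod Np^r\}.
\]
It is Galois over $\Q$. We have $\Gal(K_{m,n}/K_{1,n})=\prod_{\ell\mid m}G_\ell$, where $G_\ell=(\cO_K/\ell)^\times/\F_\ell^\times$. Put $\cG_n=\Gal(K_{1,n}/K)$ and $\cG=\varprojlim\cG_n$. Since $\xi_0\circ\Ver=\epsilon_g$, the character $\xi_0\Psi$ factors through $\cG$.

Choose cyclic subgroups $C_\ell\subset E$ of order $\ell$. Choose $C\cong\Q_p/\Z_p$ in $E$ meeting $E[v]$ and $E[\bar v]$ trivially. Let $x_{m,n}$ be the quotient of $x$ by $C[p^n]+\sum_{\ell\mid m}C_\ell$, and put $y_{m,n}=\Pi(x_{m,n})\in A(K_{m,n})$. The usual relations hold (compare \cite[Proposition~3.7]{Gro}):
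\begin{equation}\label{ES}
\Tr y_{m,n+1}=\alpha y_{m,n},\qquad\Tr y_{m\ell,n}=a_\ell y_{m,n},\qquad y_{m\ell,n}\equiv\Frob_\ell y_{m,n}.
\end{equation}
The congruence holds modulo every prime above $\ell$, provided $\ell\equiv-1\bmod Np^r$.

The group $A(K^{\rm ab})[p^\infty]$ is finite, by irreducibility. After multiplying $\Pi$ by another integer, all $y_{m,n}$ lie in an $\cO_g[G_K]$-submodule $\mathcal M\subset A(K^{\rm ab})$ without $p$-torsion. We may also assume that they lie in the identity components at the primes dividing $N$, because $K_{m,n}/K_{1,r}$ is unramified there.

Let $H_n$ be the completion of $K_{1,n}$ above $v$, and put $D_n=\Gal(H_n/\Q_p)$ and $D=\varprojlim D_n$. Let $d$ be minimal such that $v^d=(\pi_v)$ with $\pi_v\equiv1\bmod N\bar v^r$. By class field theory, the norm group of $H_n$ is generated by $\pi_v/\bar\pi_v$ and $1+p^n\Z_p$. So $H_\infty$ is the fixed field in $\Q_p^{\rm ab}$ of
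\[
\delta=\Fr^d\tau_u,\qquad u=\bar\pi_v^2 .
\]
The image of $\delta$ in $G_\ell$ is the class of $\pi_v^{\pm1}$. All local statements below have analogues at $\bar v$.

\begin{lemma}\label{H0}
The representation $V_g(1)$ has no nonzero $G_{H_\infty}$-invariants. Hence, for $w\mid p$, the group $\rH^0(K_w,M)$ is finite, and $\varprojlim_j\rH^1(K_w,V_j)$ is free of rank $2$ over $R$ with reductions $\rH^1(K_w,V_j)$.
\end{lemma}
\begin{proof}
Otherwise, after enlarging $F$, the local representation contains a character that is trivial on $\delta$. This character is potentially crystalline. So it is the product of a finite order character, a power $\chi^i$, and an unramified character $\Fr\mapsto a$. By purity $|a|=p^{1/2-i}$. Since $|u|=p^d$, its value at $\delta$ has complex absolute value $p^{d/2}$, a contradiction. The rest follows from local duality and the Euler characteristic formula.
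\end{proof}

\subsection{Twisting}\label{ss:twist}
An \emph{$\alpha$-system} is a sequence $z_n\in\rH^1(\cT_A\otimes\cO[\cG_n])$ such that $z_{n+1}$ maps to $\alpha z_n$. Here $\rH^i$ is local, global or patched cohomology (see \S\ref{ss:classes}), and $\cG$ may be replaced by $D$. We use only long exact sequences and finite generation. By Shapiro's lemma and Kummer theory, points satisfying the first relation of \eqref{ES} give an $\alpha$-system.

Let $\psi$ be a character of $\cG$ with values in a finite flat $\cO$-algebra $\cO'$. It induces maps $\cO[\cG_n]\to\cO'/p^{n-c_0}$ for some constant $c_0$. Let $p^{c_1}$ kill the torsion of $\rH^2(\cT_A\otimes\psi)$. Then $p^{c_1}\psi(z_n)$ lifts to some $w_n\in\rH^1(\cT_A\otimes\psi)$, unique modulo $p^{n-c_0}$, and $w_{n+1}\equiv\alpha w_n\bmod p^{n-c_0}$. Since $\ord_p\alpha<1$, the limit
\[
z(\psi)=p^{-c_1}\lim_n\alpha^{-n}w_n\in\rH^1(\cT_A\otimes\psi)[1/p]
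\]
exists. The following properties are immediate from the construction.
\begin{itemize}
\item $z(\psi)$ is continuous in $z$, and commutes with localization and change of $\cO'$.
\item For the Galois action of $\lambda\in\cO\llbracket\cG\rrbracket$ we have $(\lambda z)(\psi)=\psi^{-1}(\lambda)z(\psi)$.
\item If $z(\psi)=0$, then one power of $p$ kills every $\psi(z_n)$.
\end{itemize}

\subsection{Local cohomology groups at $p$}\label{ss:local}
The variety $A$ has good reduction over $\Z_p[\mu_{p^r}]$. Let $\hat A$ be its formal group there. Let $\log$ be the $F$-linear logarithm, normalized by $d\log\Pi=g\,dq/q$.

Let $\Gal(\Q_p^{\rm ab}/\Q_p)$ act on $W[\mu_{p^r}]\llbracket t-1\rrbracket$ through the coefficients and by $t\mapsto t^\chi$. Let $\varphi$ act by $\Fr$ on the coefficients and by $t\mapsto t^p$. By Lang's theorem, $W\llbracket t-1\rrbracket$ has a $\delta$-invariant coordinate $Z$ vanishing at $t=1$. So the rings of $\delta$-invariants are
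\[
B=W(\F_{p^d})\llbracket Z\rrbracket\subset B'=W(\F_{p^d})[\mu_{p^r}]\llbracket Z\rrbracket .
\]
The operator $\varphi^d$ acts on $Z^iB/Z^{i+1}B$ by $(\pi_v/\bar\pi_v)^i$, which has complex absolute value $1$. Therefore
\begin{equation}\label{bij}
1-\beta^{-1}\varphi\text{ is bijective on }(Z^iB/Z^{i+1}B)\otimes F\text{ for all }i\ge0.
\end{equation}

For $y\in\hat A(\fm_{B'})_\cO$, apply the normalized trace down to $W[1/p]$ to the coefficients of $\log y$. The result is the Amice transform of a distribution $\nu_y$ on $\Z_p$. Invariant differentials are integral up to a constant. So $a\,d\nu_y(a)$ is a measure, uniformly bounded and weakly continuous in $y$.

Let $\nu_{y,j}$ be the restriction of $\nu_y$ to $p^j\Z_p^\times$, transported to $\Z_p^\times$. Define $\cO\llbracket D\rrbracket$-linear maps
\[
\Col_j(y)=\sum_{i=0}^{d-1}\int_{\Z_p^\times}[\Fr^{-i}\tau_a]\,d(\Fr^i\nu_{y,j})(a)\in W\llbracket D\rrbracket\otimes F .
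\]
The same formula identifies the $\delta$-invariant $W$-valued measures on $\Z_p^\times$ with $\{\lambda\in W\llbracket D\rrbracket:\Fr(\lambda)=[\Fr]\lambda\}$. By Lang's theorem this module is $\Omega\,\Z_p\llbracket D\rrbracket$ for a unit $\Omega$.

Let $\cN$ be the module of those $y$ for which $\log y$ has coefficients in $W\otimes F$ and
\begin{equation}\label{psi}
\sum_{\zeta^p=1}y(\zeta t)=\alpha\,\varphi(y).
\end{equation}
Fix a generator $(\zeta_n)$ of $\Z_p(1)$. For $y\in\cN$, the points $y_n=\Fr^{-n}(y(\zeta_n))\in A(H_n)_\cO$ form an $\alpha$-system. By \eqref{psi}, the part of $\log y$ supported on $p\Z_p$ is $\beta^{-1}\varphi\log y$. So $\nu_{y,0}$ has transform $(1-\beta^{-1}\varphi)\log y$, and
\begin{equation}\label{colj}
\Col_j(y)=(\beta^{-1}[\Fr])^j\Col_0(y)\qquad(y\in\cN).
\end{equation}

\begin{proposition}\label{local}
\begin{enumerate}
\item $\Col_0$ is an isomorphism $\cN[1/p]\to\Omega\,\cO\llbracket D\rrbracket[1/p]$.
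\item Let $\be\in\cN$ generate $\cN[1/p]$. Then $\be(\psi)\ne0$ for every character $\psi\colon D\to\cO^\times$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) If $\Col_0(y)=0$, then $\log y=0$ by \eqref{bij}, so $y$ is torsion.

For surjectivity we use the expansion $\Pi_\infty(q)$ of $\Pi$ at the cusp. It is integral by the N\'eron mapping property, and its logarithm is $l(q)=\sum a_nq^n/n$. The series $l(q)-\beta^{-1}l(q^p)$ is integral. For $b\in Z^iB$ with $i\ge1$ we have $\varphi b\equiv b^p\bmod p$, and hence $l(\varphi b)\equiv l(b^p)\bmod p$. Therefore
\[
(1-\beta^{-1}\varphi)\log\Pi_\infty(b)\in Z^iB\otimes\cO ,
\]
and this is congruent to $(1-\beta^{-1}\varphi)b$ modulo $Z^{i+1}$.

For $i\ge2$, the operator $\beta^{-1}\varphi$ is divisible by $p$ on the $i$-th graded piece. By successive approximation, every element of $Z^2B\otimes\cO$ is of the form $(1-\beta^{-1}\varphi)\log y$. The two remaining graded pieces are reached, up to a power of $p$, by \eqref{bij} and the exponential map.

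If the given element is supported on $\Z_p^\times$, then \eqref{psi} holds for $y$ after taking logarithms. So a multiple of $y$ lies in $\cN$.

(2) \emph{Case I: $\psi$ has finite order.} Choose $n$ such that $\psi$ factors through $D_n$. We must show that $\sum_{\sigma\in D_n}\psi(\sigma)\sigma(\log\be(\zeta_n))\ne0$. With $b=(1-\beta^{-1}\varphi)\log\be$ we have
\[
\log\be(\zeta_n)=\sum_{j=1}^n(\beta^{-1}\Fr)^{n-j}b(\zeta_j)+(\beta^{-1}\Fr)^n\log\be(1).
\]
Suppose $\psi$ has conductor $p^j>1$. Then only the $j$-th term contributes. It gives a nonzero multiple of a Gauss sum times $\psi^{-1}(\Col_0\be)$, which is invertible by (1).

Suppose $\psi$ is unramified. By \eqref{psi}, the sum of $\log\be(\zeta_n)$ over inertia is
\[
(\alpha\Fr)^{n-1}(\alpha\Fr-1)\log\be(1)=(\alpha\Fr)^{n-1}(\alpha\Fr-1)(1-\beta^{-1}\Fr)^{-1}b(1).
\]
As $\alpha$ is not a root of unity, we again get a nonzero multiple of $\psi^{-1}(\Col_0\be)$.

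\emph{Case II: $\psi$ has infinite order.} Suppose $\be(\psi)=0$. Choose $Q\in\cO[D]$ generating the kernel of $\psi^{-1}$ on $\cO\llbracket D\rrbracket[1/p]$. It is invertible in each $F[D_n]$. The maps $\cO[D_n]/Q\to\cO/p^{n-c_0}$ have kernels of bounded exponent. By \S\ref{ss:twist} and Shapiro's lemma, there is a constant $c_2$ with
\[
p^{c_2}\be_n\in Q\cdot\rH^1(H_n,\cT_A)\quad\text{for all }n.
\]
The quotient of $\rH^1(H_n,\cT_A)$ by the Kummer image is torsion-free, so $Q$ is injective on it. The residue field of $H_n$ does not depend on $n$. After increasing $c_2$, we thus have $p^{c_2}\be_n\in Q\cdot\hat A(\fm_{H_n})_\cO$.

Evaluation at $\zeta_n$ maps $B'$ onto $\cO_{H_n}$. Its kernel is generated by an Eisenstein polynomial in $Z$ of degree $p^{n-r}$. So there are $z^{(n)}\in\hat A(\fm_{B'})_\cO$ with
\[
p^{c_2}\be-Qz^{(n)}=z'_n+z''_n,\qquad z'_n\in\hat A(Z^{p^{n-r}}B')_\cO,\quad z''_n\in\hat A((\zeta_r-1)B')_\cO .
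\]
Apply $\psi^{-1}\circ\Col_j$, which kills $Qz^{(n)}$. For fixed $j$, the value on $z'_n$ tends to $0$ as $n\to\infty$. The series $\log z''_n$ have uniformly bounded coefficients, so the value on $z''_n$ is bounded independently of $n$ and $j$.

By \eqref{colj}, $\beta^{-j}\psi^{-1}(\Col_0\be)$ is therefore bounded in $j$. Since $\ord_p\beta>0$, we get $\psi^{-1}(\Col_0\be)=0$. This contradicts (1).
\end{proof}

For $w\mid p$, let $\be_w\in\varprojlim_j\rH^1(K_w,V_j)\cong R^2$ be the limit of the twists of $\be$ by $\xi_0\Psi\bmod T^j$. By Proposition~\ref{local}(2), it is not divisible by $T$. Let $\kappa_1\in\varprojlim_j\rH^1(G_{K,S},V_j)$ be the corresponding twist of $(y_{1,n})_n$.

\begin{proposition}\label{erl}
Let $w\mid p$.
\begin{enumerate}
\item Let $\partial\in\Z[G_K]$, and suppose the points $\partial y_{m,n}$ are rational over the completions of $K_{1,n}$ above $w$. Then the twist of the semi-local $\alpha$-system they define lies in $R\be_w$.
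\item We have $\loc_v\kappa_1=\vartheta\be_v$ with $\ord_T\vartheta=\ord_T\Theta(g,\xi)$, and $\loc_{\bar v}\kappa_1\ne0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $w=v$. By (K3), each conjugate of the sequence $(x_{m,n})_n$ has the form $(\Fr^{-n}x')(\zeta_n^a)$, with $x'$ a canonical lift and $a\in\Z_p^\times$. The point $\Pi(x'(t^a))$ is integral by the N\'eron mapping property, so a multiple of it lies in $\hat A$. It satisfies \eqref{psi}, because $\sum_{\zeta^p=1}x'(\zeta t)$ is the image of $(\Fr x')(t^p)$ under $U_p$.

So a multiple of $(\partial y_{m,n})_n$ comes from a power series point $y$ satisfying \eqref{psi}. The point $\delta y-y$ vanishes at every $\zeta_n$ with $n\ge r$, so it is zero. Thus $y\in\cN$, and (1) follows from Proposition~\ref{local}(1).

For (2), choose $(\zeta_n)$ so that $x_{1,n}=(\Fr^{-n}x)(\zeta_n)$, and put $\psi=\xi_0\Psi$. Then $\loc_v\kappa_1$ is the sum of $\psi(\sigma)$ times the twist of $\Pi((\sigma x)(t))$, over representatives $\sigma$ of $\cG/D$ with $\chi(\sigma)=1$. By (K2), the measure $\nu_{y,0}$ of that point is $a^{-1}d\mu_{g,\sigma x}(a)$.

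Now $\psi(\tau_a)a=\xi\Psi(\tau_a)$. Applying $\psi^{-1}\circ\Col_0$ and summing therefore gives \eqref{theta}, with each ideal class repeated equally often. So $\vartheta\cdot\psi^{-1}(\Col_0\be)$ is a positive integer times $\Theta(g,\xi)$, and $\psi^{-1}(\Col_0\be)$ is a unit in $\Lambda^\nr[1/p]$.

For $n\ge r$, the groups $E[v^r]$ and $E[\bar v^r]$ have the same image in $E/C[p^n]$. So the points $x_{m,n}$ of $X$ have the same description with $\bar v$ in place of $v$. The hypotheses on $\xi$ are symmetric in $v$ and $\bar v$. Hence the argument applies at $\bar v$, and the resulting function $\Theta$ is nonzero by Theorem~\ref{mu}.
\end{proof}

The representation $\Ind_K^\Q V_j$ is the tensor product of $V_g(1)$ and $\Ind_K^\Q(\xi_0\Psi)$. The first factor has an alternating pairing with multiplier $\epsilon_g^{-1}\chi$. The second has a symmetric pairing with multiplier $\epsilon_g$. So the local Tate pairings on the cohomology of $\Ind_K^\Q V_j$ are perfect and symmetric.

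At $p$, the summands $\rH^1(K_v,V_j)$ and $\rH^1(K_{\bar v},V_j)$ are isotropic. The class $\kappa_1$ is unramified outside $p$. The global reciprocity law thus gives $2\langle\loc_v\kappa_1,\loc_{\bar v}\kappa_1\rangle=0$. By Proposition~\ref{erl},
\begin{equation}\label{orth}
\langle\be_v,\be_{\bar v}\rangle=0.
\end{equation}

\subsection{Kolyvagin classes}\label{ss:classes}
Put $L=K_{1,\infty}(A[p^\infty],(\pi_v/\bar\pi_v)^{1/p^\infty})$, and fix a non-principal ultrafilter on $\mathbf N$. A \emph{Kolyvagin ultraprime} is a sequence $\ell=(\ell_i)$ of primes, each with a place of $\overline\Q$, whose Frobenius elements converge along the ultrafilter to $c$ in $\Gal(L/\Q)$. From now on $m=(m_i)$ denotes a product of distinct Kolyvagin ultraprimes.

We use patched cohomology as in \cite[\S2]{Swe}. For a finite module $Y$, the groups $\rH^a(G_{K,Sm_i},Y)$ have bounded order, and $\rH^a_m(Y)$ is their ultraproduct. For lattices we take inverse limits, and for vector spaces we then invert $p$. Local groups at $\ell$ are defined in the same way. These operations are exact, so long exact sequences, local duality and the global reciprocity law carry over.

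We have
\[
\varprojlim_j\rH^1(K_\ell,V_j)=\rH_{\rm f}\oplus\rH_{\rm tr}.
\]
Here $\rH_{\rm f}$ consists of the unramified classes and $\rH_{\rm tr}$ of those that factor through $G_\ell$. Evaluation at $\Frob_\ell^2$, respectively at a generator $\sigma_\ell$ of $G_\ell$, identifies each summand with $V\otimes R$. Both are isotropic, so they are dual to each other.

Let $\Sel(m,V_j)\subset\rH^1_m(V_j)$ consist of the classes that are unramified at $w\mid N$, multiples of $\be_w$ at $w\mid p$, and transverse at $\ell\mid m$. These conditions are isotropic, by \eqref{orth}. Under $V_j\hookrightarrow V_{j+1}$, each condition is the preimage of the next. Since $V^{G_K}=0$, it follows that $\Sel(m,V_j)=\Sel(m,V_{j+1})[T^j]$. Put
\[
\cX(m)=\Hom_F\big(\varinjlim_j\Sel(m,V_j),F\big),\qquad\cS(m)=\varprojlim_j\Sel(m,V_j)=\Hom_R(\cX(m),R).
\]
Then $\cX(m)$ is generated over $R$ by $\rho(m)=\dim_F\Sel(m,V)$ elements.

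\begin{proposition}\label{KS}
There are classes $\kappa_m\in\cS(m)$, with $\kappa_1$ as above, such that
\[
\kappa_{m\ell}(\sigma_\ell)=(c\otimes1)\,\kappa_m(\Frob_\ell^2)\quad\text{in }V_g(1)\otimes R .
\]
\end{proposition}
\begin{proof}
First let $m$ be a product of actual primes whose Frobenius is $c$ on the field $K_{1,r}(A[p^{e+1}],(\pi_v/\bar\pi_v)^{1/p^e})$. Then $p^{e+1}$ divides $\ell+1$ and $a_\ell$. Put
\[
\partial_\ell=\sum_{i=1}^\ell i\sigma_\ell^i,\qquad P_m=\Big(\prod_{\ell\mid m}\partial_\ell\Big)y_{m,n}.
\]
By \eqref{ES}, $P_m$ is invariant under $G_{K_{1,n}}$ modulo $p^e\mathcal M$. Choose $P'$ with $p^eP'=P_m$. Kolyvagin's cocycle
\[
\sigma\longmapsto(\sigma-1)P'-p^{-e}(\sigma-1)P_m,
\]
with the second term taken in $\mathcal M$, defines $\kappa_{m,n}\in\rH^1(K_{1,n},A[p^e])$. These classes are compatible in $e$, and form an $\alpha$-system in $n$. They are unramified outside $mp$, by the choice of $\Pi$.

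We have $(\sigma_\ell-1)\partial_\ell=\ell+1-\Tr$. Reduce modulo $\ell$, and use \eqref{ES} and the Eichler--Shimura relation. This gives
\[
\kappa_{m\ell,n}(\sigma_\ell)=\frac{a_\ell-(\ell+1)\Frob_\ell}{p^e}\overline P_m,\qquad\kappa_{m,n}(\Frob_\ell^2)=\frac{a_\ell\Frob_\ell-(\ell+1)}{p^e}\overline P_m .
\]
The first value is $\Frob_\ell$ applied to the second. The reduction of $P_{m\ell}$ is $\frac{\ell(\ell+1)}2\Frob_\ell\overline P_m$, which is divisible by $p^e$. So $\kappa_{m\ell,n}$ is transverse at $\ell$. The same computations apply to all $\cG_n$-conjugates.

Complex conjugation inverts every $p^e$-th root of $\pi_v/\bar\pi_v$. So $(\pi_v/\bar\pi_v)^{(\ell+1)/p^e}\equiv1\bmod\ell$, and $\delta$ maps into $G_\ell^{p^e}$. Modulo $p^e$, the operator $\partial_\ell$ is divisible by the norm element of $G_\ell^{p^e}$. Hence, above $p$, the system $(\kappa_{m,n})_n$ is congruent modulo $p^e$ to a system as in Proposition~\ref{erl}(1).

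Now take the ultraproduct and the limit over $e$, and twist by $\xi_0\Psi\bmod T^j$. The conditions away from $p$ and the displayed relation are preserved because twisting commutes with localization. The condition at $p$ holds because twisting is continuous.
\end{proof}

\subsection{Bounding the Selmer group}\label{ss:bound}
If $\xi=\xi^c$, then $V$ extends to an odd self-dual representation of $G_\Q$. In that case $c$ splits the global and local cohomology of $V$ into eigenspaces, and the two local eigenspaces at $\ell$ are orthogonal. Call a subspace of $\rH^1_m(V)$ \emph{pure} if $\xi=\xi^c$ and the subspace lies in one eigenspace.

\begin{lemma}\label{cheb}
Let $U\subset\rH^1_m(V)$ have dimension at least $2$, and let $0\ne s\in U$. There is a Kolyvagin ultraprime $\ell\nmid m$ with $\loc_\ell s\ne0$. If $U$ is not pure, we can also arrange that $\loc_\ell|_U$ has rank $2$.
\end{lemma}
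\begin{proof}
We first show that $V\cong V^c$ forces $\xi=\xi^c$. Otherwise $g$ has CM by an imaginary quadratic field of discriminant $D'$, and $\xi^c/\xi$ is the restriction of its character \cite{Rib}. All primes dividing $D'$ split in $K$. Evaluating on the ideal $(\sqrt{D_K})$ and using quadratic reciprocity gives
\[
1=\Big(\frac{D'}{|D_K|}\Big)=-\Big(\frac{D_K}{|D'|}\Big)=-1,
\]
which is absurd.

Next, $\rH^1(\Gal(L/K),V)=0$ in abstract group cohomology. Put $L_0=K_{1,\infty}(A[p^\infty])$. By \cite{Bog}, some $\sigma\in G_{K_{1,r}}$ acts on $T_pA$ by a homothety of infinite order. Then $\sigma c\sigma c$ is trivial on $K_{1,\infty}$ and central in $\Gal(L_0/K)$, and it acts on $V$ by a scalar different from $1$. This kills the cohomology of $\Gal(L_0/K)$. There is no nonzero equivariant homomorphism from $\Gal(L/L_0)\subset\Z_p(1)$ to $V$, because the commutator subgroup has no invariants on $V$.

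Patched classes are classes of cocycles on the ultrapower of $G_K$. Let $\mathcal K$ be the kernel of the limit map from that ultrapower to $\Gal(L/K)$. By the vanishing just proved, $\rH^1_m(V)$ embeds in the equivariant homomorphisms $\mathcal K\to V$. For $h\in\mathcal K$, Chebotarev's theorem, applied at each index, gives a Kolyvagin ultraprime $\ell\nmid m$ with
\[
\loc_\ell z=z((ch)^2)=z(chc)+z(h)\qquad(z\in U).
\]
As $h$ varies, these maps form a subgroup of $\Hom(U,V)$. Such a subgroup is Zariski dense in its $F$-span.

If $\xi\ne\xi^c$, then $V$ and $V^c$ are absolutely irreducible and non-isomorphic. So the pairs of maps $z\mapsto z(h)$ and $z\mapsto z(chc)$ span $\Hom(U,V)\oplus\Hom(U,V^c)$. The span of the maps $\loc_\ell$ is then all of $\Hom(U,V)$.

If $\xi=\xi^c$, let $U^\pm$ be the projections of $U$ to the eigenspaces. On $U^\pm$ we have $\loc_\ell z=(1\pm c)z(h)$. So the span is the image of $\Hom(U^+,V^+)\oplus\Hom(U^-,V^-)$. It contains a map of rank $2$ on $U$ if $U^+$ and $U^-$ are both nonzero.

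In each case the required conditions are open and nonempty on the span.
\end{proof}

Let $\tor(m)$ be the length of the torsion submodule of $\cX(m)$. Let $\ind(m)$ be the exact power of $T$ dividing $\kappa_m$ in $\cS(m)$.

\begin{proposition}\label{howard}
If $\kappa_m\ne0$, then $\cX(m)$ has rank $1$ and $\tor(m)\le2\ind(m)$.
\end{proposition}
\begin{proof}
We use induction on $\rho(m)$. For a given value of $\rho(m)$, we treat the non-pure Selmer groups first. If $\rho(m)=1$, then $\cX(m)\cong R$ and we are done.

Let $\rho(m)\ge2$. Write $\kappa_m=T^{\ind(m)}s$, so that $s$ has nonzero image $\bar s\in\Sel(m,V)$. Choose $\ell$ by Lemma~\ref{cheb} for $\bar s$ and $U=\Sel(m,V)$.

Suppose $\loc_\ell|_U$ has rank $2$. By reciprocity, every class in $\Sel(m\ell,V)$ is trivial at $\ell$. So $\rho(m\ell)=\rho(m)-2$.

Suppose instead that $U$ is pure. The classes of $\Sel(m\ell,V)$ that are trivial at $\ell$ form a subspace of $U$ of dimension $\rho(m)-1\ge1$. By reciprocity against $\bar s$, the localization of $\Sel(m\ell,V)$ lies in the transverse line of the opposite sign. So either $\rho(m\ell)=\rho(m)-1$, or $\rho(m\ell)=\rho(m)$ and $\Sel(m\ell,V)$ is not pure.

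By Proposition~\ref{KS}, $\loc_\ell\kappa_{m\ell}$ is exactly divisible by $T^{\ind(m)}$. In particular $\kappa_{m\ell}\ne0$, and the induction hypothesis applies to $m\ell$. Let $s'$ generate $\cS(m\ell)$, and let $T^b$ exactly divide $\loc_\ell s'$. Then
\[
\ind(m)=\ind(m\ell)+b .
\]
Let $\cX_\ell$ be the dual of the group of Selmer classes that are trivial at $\ell$. Local duality gives exact sequences
\[
\rH_{\rm f}\to\cX(m\ell)\to\cX_\ell\to0,\qquad\rH_{\rm tr}\to\cX(m)\to\cX_\ell\to0 .
\]
By reciprocity, the first maps kill $\loc_\ell s$ and $\loc_\ell s'$ respectively.

Since $\loc_\ell s$ is not divisible by $T$, the image of $\rH_{\rm f}$ is cyclic. It has colength $b$ in the free quotient of $\cX(m\ell)$. Hence $\len\cX_\ell=\tor(m\ell)+b$.

The image of $\rH_{\rm tr}$ is a quotient of $R\oplus R/T^b$, and $s\colon\cX(m)\to R$ maps it onto $R$. So $\cX(m)$ has rank $1$, and
\[
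\tor(m)\le b+\len\cX_\ell=\tor(m\ell)+2b\le2\ind(m).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{wt2}]
By Proposition~\ref{erl}, $\kappa_1\neq0$. Let $s$ generate $\cS(1)$, normalized so that $\loc_vs=T^a\be_v$. Then $\ord_T\Theta=\ind(1)+a$.

Let $\cX'$ be the dual Selmer module obtained by dropping the condition at $\bar v$. Let $\cX''$ be obtained from it by imposing triviality at $v$. There are exact sequences
\[
R\be_v\to\cX'\to\cX(1)\to0,\qquad\Hom_R(R\be_v,R)\to\cX'\to\cX''\to0 .
\]
By reciprocity and \eqref{orth}, the first map of the first sequence kills $T^a\be_v$. So $\cX'$ has the same free quotient as $\cX(1)$, and its torsion has length at most $\tor(1)+a$. In the second sequence, the cyclic image has colength $a$ in that free quotient. By Proposition~\ref{howard},
\[
\len\cX''\le\tor(1)+2a\le2\ord_T\Theta .
\]

It remains to compare $\cX''$ with $\fX(g,\xi)$. A Selmer class for $M$ that is killed by $T^j$ lifts to $\rH^1(G_{K,S},M[T^j])$, and $M[T^j]$ is the quotient of $V_j$ by a lattice. The lift is unramified at $w\mid N$, because $M^{I_w}$ is $T$-divisible. Its localization at $v$ lies in a finite group, by Lemma~\ref{H0} and the proof of Proposition~\ref{euler}. So the $\cO$-rank of $\fX(g,\xi)/T^j$ is at most $\dim_F\cX''/T^j$ for every $j$. This proves \eqref{goal}.
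\end{proof}

\section{Proofs of the Iwasawa Main Conjectures}\label{s:imc}

\subsection{Density of good forms}\label{ss:dense}
Call a newform \emph{nearly good} if it is the twist of a good form by a Dirichlet character of $p$-power conductor. Consider all newforms of tame level dividing $N$, with coefficients in $\overline\Q_p$. Let $\mathbb T$ be the algebra of functions on this set that is topologically generated over $\cO$ by the $a_n$ with $(n,Np)=1$, for the topology of pointwise convergence. It is compact. By Chebotarev's theorem, it contains the trace and the determinant on $V_g$ of every element of $G_\Q$.

\begin{proposition}\label{dense}
If $\mathbf t\in\mathbb T$ vanishes at all nearly good forms, then $\mathbf t=0$.
\end{proposition}
\begin{proof}
For $r\ge2$ put
\[
U_r=1+p^rM_2(\Z_p),\qquad\Delta_r=(1+p^r\Z_p)/(1+p^{2r}\Z_p).
\]
The lower right entry is a homomorphism $U_r\to\Delta_r$. Let $Y_r$ be the open adelic modular curve of level $U_1(N)U_r$. The ring $\mathcal B_r=\cO[\Delta_r]/(\sum_{\sigma\in\Delta_r}\sigma)$ defines a local system on $Y_r$. It surjects onto the constant system $\cO/p^r$. Since $Y_r$ is affine, we get a Hecke equivariant surjection
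\begin{equation}\label{onto}
\rH^1(Y_r,\mathcal B_r)\twoheadrightarrow\rH^1(Y_r,\cO/p^r).
\end{equation}

\emph{Step 1: the cusp forms in $\rH^1(Y_r,\mathcal B_r)[1/p]$ are nearly good.} The local component at $p$ of such a form has a vector on which $U_r$ acts through a nontrivial character of $\Delta_r$. We may take it to be an eigenvector for the integral diagonal torus. Twist, and conjugate by $\mathrm{diag}(p^r,1)$. This gives a representation of conductor at most $p^{2r}$ whose central character has conductor greater than $p^r$.

For supercuspidal representations, and for ramified twists of Steinberg or unramified representations, the conductor exponent is at least twice that of the central character. So the local component is a principal series $\pi(\mu_1,\mu_2)$ with $\mu_1/\mu_2$ ramified. There are two twists in which one of the $\mu_i$ is unramified. The product of their coefficients $a_p$ is $p$ times a root of unity, so one of them is good.

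\emph{Step 2: weight $k\ge2$.} Let $f$ have weight $k\ge2$. Since $V_f$ is absolutely irreducible, some $\tau$ in the commutator subgroup of $G_\Q$ has trace different from $2$ on it.

Fix a large $r$. Consider the finitely many eigensystems given by $f$, $\rH^0(Y_r,F)$ and $\rH^1(Y_r,\mathcal B_r)[1/p]$. On these the abstract Hecke algebra over $\cO$ has closed image. So we can choose Hecke operators $\mathbf t_r$ and $\mathbf h_r$ as follows: $\mathbf t_r$ agrees with $\mathbf t$ on the cuspidal systems, and $\mathbf h_r$ takes the value $\mathrm{tr}(\tau)-2$ on every system.

The Hecke action on these spaces is semisimple, and $\mathbf h_r$ vanishes on the non-cuspidal systems. By Step~1, $\mathbf h_r\mathbf t_r$ kills $\rH^1(Y_r,\mathcal B_r)[1/p]$. The torsion of $\rH^1(Y_r,\mathcal B_r)$ is a quotient of
\[
\rH^0(Y_r,\mathcal B_r\otimes F/\cO)\cong\rH^0(Y_r,\cO)/p^r,
\]
so $\mathbf h_r$ kills it. By \eqref{onto}, $\mathbf h_r^2\mathbf t_r$ kills $\rH^1(Y_r,\cO/p^r)$.

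The integral local system $\mathrm{Sym}^{k-2}$ is constant modulo $p^r$ on $Y_r$. So $\mathbf h_r^2\mathbf t_r$ kills $\rH^1(Y_r,\mathrm{Sym}^{k-2})/p^r$. The form $f$ occurs in that cohomology, and hence
\[
(\mathrm{tr}(\tau\mid V_f)-2)^2\,\mathbf t(f)\equiv0\pmod{p^r}.
\]
Letting $r\to\infty$ gives $\mathbf t(f)=0$.

\emph{Step 3: weight $1$.} On a finite set of newforms, the $\cO$-span of the functions $a_n$ is already an algebra. Indeed the span is closed, and $a_ma_n$ is a limit of functions $a_{m'n}$, where $m'$ is obtained from $m$ by replacing each prime by a new prime with nearby Frobenius.

Let $f$ have weight $1$, and let $G\equiv1\pmod p$ be an Eisenstein series of level $1$. Write $\mathbf t=\sum c_na_n$, with $c_n\in\cO$, on the set consisting of $f$ and the newforms that contribute to $fG^{p^j}$. By Step~2 this functional kills $fG^{p^j}$. Hence $\mathbf t(f)\equiv0\bmod p^j$ for all $j$.
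\end{proof}

Let $\mathbb I$ be the algebra of functions on the pairs $(g,\xi')$ of tame level dividing $N$ that is topologically generated by $\mathbb T$ and the functions $\xi'(\sigma)$ for $\sigma\in G_K$.

\begin{corollary}\label{densepairs}
An element of $\mathbb I$ that vanishes whenever $g$ is nearly good is zero.
\end{corollary}
\begin{proof}
Put $\mathcal C=\Gal(K(\bar\fN p^\infty)/K)$. The image of the transfer in $\mathcal C$ is $\mathcal Z\cong((\Z/N)^\times\times\Z_p^\times)/\{\pm1\}$. The characters $w_g$ define a continuous character $\mathcal Z\to\mathbb T^\times$.

Choose a continuous section $s\colon\mathcal C/\mathcal Z\to\mathcal C$. The ring $\mathbb I$ is a quotient of $\mathbb T\llbracket\mathcal C\rrbracket$. So each of its elements has the form
\[
(g,\xi')\longmapsto\int_{\mathcal C/\mathcal Z}\xi'(s(y))\,d\mu_g(y)
\]
for a $\mathbb T$-valued measure $\mu$. For fixed $g$, we may multiply $\xi'$ by any character of $\mathcal C/\mathcal Z$. The hypothesis therefore gives $\mu_g=0$ for every nearly good $g$. By Proposition~\ref{dense}, $\mu=0$.
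\end{proof}

\subsection{Proofs of the main results}

\begin{theorem}\label{div}
Let $(f,\xi)$ be a pair with $\cF(\bT)\not\equiv0\pmod\varpi$. Then $\cF(\bT)$ divides $\Theta(f^\flat,\xi)^2$ in $\Lambda^\nr$.
\end{theorem}
\begin{proof}
The profinite ring $\mathbb I$ is a product of local rings. Let $\mathbb I_\fm$ be the factor consisting of functions on the pairs congruent to $(f,\xi)$. We first show that both sides interpolate over $\mathbb I_\fm$.

Approximate $\mathcal A$ by matrices over $\Z[\mathfrak G]$. Amitsur's formula \cite{Ami} expresses the determinant of a sum of matrices as an integral polynomial in the coefficients of the characteristic polynomials of their products. Apply it to the summands $e_{ij}\otimes\rho(\sigma)$, where $e_{ij}$ is a matrix unit. It shows that $\det\rho(\mathcal A)$ is a limit of integral polynomials, independent of $\rho$, in the traces and determinants of $\rho$. By compactness there is $\mathbf F\in\mathbb I_\fm\llbracket T\rrbracket$ that specializes to $\cF$ at every congruent pair.

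Take a finite set of newforms $g$ that is stable under $G_F$. Consider the lattice of forms with $q$-expansion over $\cO$ in the span of the $g^\flat$. Its dual is spanned by the $a_n$ with $(n,Np)=1$. By (K1), for each compact open $U\subset\Z_p^\times$, the functional $h\mapsto\mu_{h,\sigma x}(U)$ is integral on this lattice. So it is a $(W\otimes\cO)$-linear combination of these $a_n$. Passing to the limit over finite sets and using \eqref{theta}, we obtain $\boldsymbol\Theta\in\mathbb I_\fm\llbracket T\rrbracket\hat\otimes W$ that specializes to each $\Theta(g^\flat,\xi')$.

By hypothesis, $\mathbf F$ is nonzero modulo $\fm$. Weierstrass division gives
\[
\boldsymbol\Theta^2=\mathbf U\,\mathbf F+\mathbf R,
\]
where $\mathbf R$ is a polynomial of degree less than the Weierstrass degree of $\mathbf F$.

Let $(g,\xi')$ be a congruent pair with $g$ nearly good. Twisting $g$ and $\xi'$ by a character of $p$-power conductor changes neither side. So Theorem~\ref{wt2}, Corollary~\ref{algcomp} and \eqref{deplete} show that $\mathbf F$ divides $\boldsymbol\Theta^2$ at $(g,\xi')$ after inverting $p$. By uniqueness of the remainder, $\mathbf R$ vanishes at $(g,\xi')$.

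Expand the coefficients of $\mathbf R$ in a topological basis of $W$ over $\Z_p$. Corollary~\ref{densepairs} shows that every coordinate is zero. So $\mathbf R=0$, and we specialize at $(f,\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Theorem~\ref{eis}, the elements $\cF(\bT)$ and $\Theta(f^\flat,\xi)^2$ have $\mu$-invariant $0$ and the same $\lambda$-invariant. By Theorem~\ref{div}, the first divides the second. So they agree up to a unit. Now cancel $\mathcal E(f,\xi)^2$, using Corollary~\ref{algcomp} and \eqref{deplete}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Choose $N$ divisible by both tame levels. The reductions of $\cF$ agree for the two pairs, by Corollary~\ref{algcomp}. The reductions of $\Theta(f^\flat,\xi)$ and $\Theta(f'^\flat,\xi')$ agree by (K1), and they are nonzero by Theorem~\ref{mu}.

The module $\fX$ is finitely generated over $\cO$ exactly when $\cF\not\equiv0\pmod\varpi$. So (1) follows from Theorem~\ref{div}, after cancelling $\mathcal E^2$.

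If (IMC) holds for $(f,\xi)$, then $\cF$ and $\Theta(f^\flat,\xi)^2$ have the same nonzero reduction up to a unit. The same is then true for $(f',\xi')$. So the divisibility of Theorem~\ref{div} is an equality for $(f',\xi')$, which proves (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
Under the stated hypotheses, (IMC) holds for $(f_E,\chi)$ by \cite[Theorem 1.2.4(b)]{BCS}. Let $\omega$ be the Teichm\"uller character. The pair $(f\otimes\omega^{1-r},\chi^r\omega^{1-r})$ is congruent to $(f_E,\chi)$. It has the same Selmer group and the same $p$-adic $L$-function as $(f,\chi^r)$. Apply Theorem~\ref{B}(2).
\end{proof}

\end{document}
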